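\documentclass[10pt]{article}
\usepackage{a4wide,amsmath,amssymb}
\newtheorem{defi}{\textbf{Definition}}[section]
\newtheorem{theo}[defi]{\textbf{Theorem}}
\newtheorem{lemma}[defi]{\textbf{Lemma}}
\newtheorem{prop}[defi]{\textbf{Proposition}}
\newtheorem{coro}[defi]{\textbf{Corollary}}
\newcommand{\G}{\Gamma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\Sh}{\operatorname{Sh}}
\newcommand{\inte}{\operatorname{int}}

\title{Parabolic groups acting on spheres,\\ and hyperbolization of topological manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{center}
{\footnotesize {\bf Abstract.}
We determine the torsion-free groups that are maximal parabolic subgroups of a relatively hyperbolic group with boundary $S^n$, for all $n\neq 4$. They are exactly the fundamental groups of closed manifolds covered by $\R^n$. These manifolds need not be triangulable, and the main step is to extend strict hyperbolization, absolute and relative, to all topological manifolds of dimension at least $6$. As an application, there are torsion-free hyperbolic groups with sphere boundary that are not fundamental groups of closed triangulable aspherical manifolds.}
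\end{center}

Let $N$ be the cross-section of a cusp in a complete Riemannian $(n+1)$-manifold of finite volume. If the curvature is $-1$, then $N$ is flat. If the curvature is pinched between two negative constants, then $N$ is infranil, and by work of P.~Ontaneda \cite{Ont} every infranilmanifold occurs. In both cases the fundamental group of the manifold acts on a sphere at infinity $S^n$, and $\pi_1N$ is the stabilizer of a point.

Relatively hyperbolic groups \cite{G,Bow} keep this action at infinity and forget the Riemannian metric. In \cite{Dah}, F.~Dahmani asked which groups can then be maximal parabolic subgroups, once the topology of the boundary is prescribed. He showed that there is almost no restriction for connected one-dimensional boundaries, and that only virtual surface groups occur for the $2$-sphere. The second result starts from an observation valid in every dimension. A maximal parabolic subgroup acts properly and cocompactly on the complement of its fixed point, hence on $\R^n$ if the boundary is $S^n$. Our first theorem says that, without torsion, this is the only restriction.

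\begin{theo}\label{t:parab}
Let $H$ be a torsion-free group, and let $n\geq1$, $n\neq4$. The following are equivalent.
\begin{enumerate}
\item $H$ is a maximal parabolic subgroup of a relatively hyperbolic group whose boundary is homeomorphic to $S^n$.
\item $H$ is the fundamental group of a closed topological manifold whose universal cover is homeomorphic to $\R^n$.
\end{enumerate}
\end{theo}

The natural tool for producing cusps is hyperbolization. It was introduced by M.~Gromov \cite{G}, developed by M.~Davis and T.~Januszkiewicz \cite{DJ}, and made strict by R.~Charney and M.~Davis \cite{CD}. Relative versions are due to Davis, Januszkiewicz and S.~Weinberger \cite{DJW} and to I.~Belegradek \cite{Bel}. All these procedures take a triangulation as input. But C.~Manolescu \cite{Man} proved that non-triangulable manifolds exist in every dimension at least $5$. From dimension $6$ on some are aspherical, by work of Davis, J.~Fowler and J.-F.~Lafont \cite{DFL}. Our second theorem dispenses with the triangulation. We write $\kappa(M)\in H^4(M;\Z/2)$ for the Kirby--Siebenmann class.

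\begin{theo}\label{t:hyp}
Let $M$ be a compact connected topological manifold of dimension $m\geq6$, whose boundary components $N_1,\dots,N_r$ $(r\geq0)$ are aspherical. There are a compact connected aspherical $m$-manifold $W$ with $\partial W=\partial M$, and a map $f:W\to M$ that is the identity on the boundary, with the following properties.
\begin{enumerate}
\item $f$ has degree one (modulo $2$ if $M$ is not orientable), and $\kappa(W)=f^*\kappa(M)$.
\item The groups $\pi_1N_i$ inject in $\pi_1W$, which is hyperbolic relative to them. In particular $\pi_1W$ is hyperbolic if $M$ is closed.
\item If every $N_i$ is covered by $\R^{m-1}$, then the boundary of $\pi_1W$, relative to the $\pi_1N_i$, is homeomorphic to $S^{m-1}$.
\end{enumerate}
The same holds for all $m\geq2$ if $M$ is a PL manifold with non-empty boundary.
\end{theo}

For PL manifolds, the existence of $W$ with the first two properties is due to \cite{CD,Bel}, and the closed case of the third property is in \cite{DJ}. Two consequences follow.

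\begin{coro}\label{c:bord}
A closed aspherical topological manifold of dimension at least $5$ that bounds a compact manifold also bounds an aspherical one, $\pi_1$-injectively. Every closed topological manifold of dimension at least $6$ is bordant to one whose components are aspherical, with hyperbolic fundamental groups.
\end{coro}

\begin{coro}\label{c:nontri}
For every $m\geq6$, there is a torsion-free hyperbolic group with boundary $S^{m-1}$ that is not the fundamental group of any closed triangulable aspherical manifold.
\end{coro}

The first corollary was known for triangulable manifolds and bordisms \cite{DJW,CD}. The second should be compared with the theorem of A.~Bartels, W.~L\"uck and S.~Weinberger \cite{BLW}, by which such a group is always the fundamental group of a closed aspherical \emph{topological} manifold. Non-triangulable aspherical manifolds with hyperbolic fundamental group were built in \cite{DFL}, but from polyhedra with non-simply connected links, and without identifying the boundary as a sphere.

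To prove Theorem \ref{t:hyp}, we hyperbolize $M$ one chart at a time. The part already treated is an aspherical submanifold. We collapse it to cone points while treating the next chart, so it never has to be triangulated again, and the new fundamental group is hyperbolic relative to the old one. Each step destroys the PL structures of the remaining charts. It preserves the Kirby--Siebenmann class, however, so new PL structures can be found. The idea of using incompatible triangulations on the two sides of a hypersurface comes from \cite{DFL}. Here the interface need not be aspherical, $\pi_1$-injective or closed, and this is what allows both the iteration and the relative statement. The construction occupies Section 2.

In Section 3 we identify the boundary, by the method of inverse limits of \cite{DJ} (see also \cite{Sw}). The method has to be adapted to complexes that have boundary and are not locally finite.

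Some cases remain open. For $n=4$ we prove Theorem \ref{t:parab} only for smoothable manifolds, and we do not prove Theorem \ref{t:hyp} for non-smoothable manifolds of dimension $4$ or $5$. For groups with torsion we treat PL actions on $\R^n$, in all dimensions (Proposition \ref{p:torsion}), but not arbitrary topological actions.

\section{About boundaries, hyperbolization and cell-like maps}

We use Bowditch's definition of relative hyperbolicity for finitely generated groups \cite{Bow}, and write $\partial(\G,\mathcal G)$, or $\partial\G$, for the boundary. Two extreme cases are allowed. If $\mathcal G=\emptyset$, then $\G$ is hyperbolic and $\partial\G$ is its Gromov boundary. If $\mathcal G=\{\G\}$, then $\partial\G$ is a point.

Suppose that $\G$ acts properly and cocompactly on a connected manifold $E$. Then $\overline E=E\cup\partial\G$ is a compact metrizable space, on which $\G$ acts as a convergence group. A sequence $p_i$ in $E$ converges to $\lambda\in\partial\G$ if and only if $p_i$ stays at bounded distance from $g_ip_0$, for some $g_i\in\G$ converging to $\lambda$.

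\begin{theo}\label{t:fine}(\cite{Bow}, Sections 8 and 9)
Let $\G$ act on a connected, fine, hyperbolic graph, with finitely many orbits of edges, finite edge stabilizers and finitely generated vertex stabilizers. Then $\G$ is hyperbolic relative to the infinite vertex stabilizers. Its boundary is the union of the Gromov boundary of the graph and of the vertices of infinite valence.

Convergence of vertices to a point of the Gromov boundary has its usual meaning. Vertices $q_i\neq v$ converge to a vertex $v$ of infinite valence if and only if the first edges of geodesics from $v$ to $q_i$ leave every finite set.
\end{theo}

\begin{theo}\label{t:refine}(\cite{DS}, Corollary 1.14, and \cite{Y})
Let $\G$ be hyperbolic relative to $\mathcal G$, and let each $G\in\mathcal G$ be hyperbolic relative to a family $\mathcal P_G$, chosen equivariantly. Then $\G$ is hyperbolic relative to $\mathcal P=\bigcup\mathcal P_G$.

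The identity of $\G$ extends to a continuous surjection $\partial(\G,\mathcal P)\to\partial(\G,\mathcal G)$. The preimage of a conical limit point is a single point. The preimage of the fixed point of $G\in\mathcal G$ is the limit set of $G$, and the inclusion of $G$ identifies it with $\partial(G,\mathcal P_G)$.
\end{theo}

We use strict hyperbolization through the following properties.

\begin{theo}\label{t:CD}(\cite{CD}, Section 7)
Fix $m\geq2$. To each finite simplicial complex $K$ of dimension $m$ one can associate a finite piecewise hyperbolic complex $\HH(K)$, made of one piece $\HH(\sigma)$ for each simplex $\sigma$, as follows.
\begin{enumerate}
\item For each subcomplex $J$, the union $\HH(J)$ of the corresponding pieces is locally CAT$(-1)$ and locally convex. The operation $\HH$ commutes with intersections.
\item $\HH(\sigma)$ is a compact PL manifold of dimension $\dim\sigma$, with boundary $\HH(\partial\sigma)$. It is a point if $\sigma$ is a vertex. It is connected and orientable, with infinite fundamental group, if $\dim\sigma=m$.
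\item The link of $\HH(\sigma)$ is PL homeomorphic to that of $\sigma$, compatibly with subcomplexes. Where $K$ is a PL (oriented) manifold, possibly with boundary, so is $\HH(K)$.
\end{enumerate}
\end{theo}

From \cite{KS} we need three facts. The class $\kappa$ is natural under restriction to submanifolds of codimension $0$. A manifold of dimension at least $6$, possibly non-compact and with boundary, has a PL structure if and only if $\kappa=0$. A PL structure near a closed subset $Q\subset M$ determines a lift of $\kappa(M)$ to $H^4(M,Q;\Z/2)$, which is compatible with excision.

A finite-dimensional compact metric space is \emph{cell-like} if it has the shape of a point. A decreasing intersection of closed discs is cell-like. A map is cell-like if all its fibres are; in particular it is onto.

\begin{theo}\label{t:CE}
\begin{enumerate}
\item (\cite{Sher}) A cell-like map between finite-dimensional compact metric spaces is a shape equivalence.
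\item A cell-like map between closed manifolds of the same dimension is a uniform limit of homeomorphisms.
\item (\cite{Bro}) If the bonding maps of an inverse sequence of compact metric spaces are uniform limits of homeomorphisms, then the limit is homeomorphic to each term.
\end{enumerate}
\end{theo}

The second assertion is classical in dimensions at most $2$. It follows from \cite{Arm} and the Poincar\'e conjecture in dimension $3$, and is proved in \cite{Q} in dimension $4$ and in \cite{Sie} above.

\section{Hyperbolizing a manifold one chart at a time}

In this section we prove Theorem \ref{t:hyp}, apart from one proposition that is postponed to Section 3. Let $M$ be as in the theorem.

\begin{defi}
Let $Y\subset M$ be a compact neighbourhood of $\partial M$ which is a submanifold with bicollared frontier. We call $Y$ \emph{good} if each component $Y_0$ satisfies the following. It is aspherical, with infinite fundamental group. The fundamental groups of the components of $\partial M$ contained in $Y_0$ inject in $\pi_1Y_0$, which is hyperbolic relative to them.

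In that case, let $\Omega$ be the preimage of the frontier of $Y_0$ in the universal cover, and put
$$S(Y_0)=\Omega\cup\partial(\pi_1Y_0),$$
a closed subset of the compactified universal cover. We call $Y$ \emph{spherical} if moreover every $S(Y_0)$ is homeomorphic to $S^{m-1}$.
\end{defi}

A collar of $\partial M$ (the empty set if $M$ is closed) is good. For its component $Y_0=N_i\times[0,1]$, the space $S(Y_0)$ is the one-point compactification of $\widetilde N_i$. Hence the collar is spherical if all the $N_i$ are covered by $\R^{m-1}$. At the other extreme, if $Y=M$, then $S(Y)$ is the boundary of $\pi_1M$. Our goal is to enlarge $Y$, modifying $M$ as we go, until nothing is left.

\medskip
Let us describe one step. Let $Y$ be good, and let $P$ be the closure of $M\setminus Y$. It is a compact manifold whose boundary is the frontier of $Y$. Assume that some open subset of $P$ is given a PL structure, as a manifold with boundary. In this open subset, let $Q$ be a regular neighbourhood of a finite subcomplex, and let $Q^+$ be a regular neighbourhood of $Q$. We assume that $Q^+\neq M$. Put
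$$U=Q\cap\partial P=Q\cap\partial Q^+.$$
This is a compact PL $(m-1)$-manifold, possibly with boundary and possibly empty.

Let $K$ be obtained from $Q^+$ by coning off $\partial Q^+$ with a vertex $o$. For a subcomplex $J\subset Q^+$, let $\hat J\subset K$ be the union of $J$ and of the cone over $J\cap\partial Q^+$. Let $R(J)$ be obtained from $\HH(\hat J)$ by replacing the point $o$ with its space of directions. By Theorem \ref{t:CD}, this space of directions is identified with $J\cap\partial Q^+$.

Thus $R(Q^+)$ is a compact PL manifold with boundary $\partial Q^+$, as in \cite{DJW,Bel}. It contains $R(Q)$ as a submanifold of codimension $0$, meeting the boundary in $U$. We define
$$M'=(M\setminus\inte Q^+)\cup_{\partial Q^+}R(Q^+),\qquad Y'=Y\cup_U R(Q).$$
Then $M'$ is a compact connected manifold with boundary $\partial M$, oriented if $M$ is. Both $Y'$ and the closure $P'$ of its complement are manifolds, so the frontier of $Y'$ is bicollared.

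\begin{lemma}\label{l:map}
There is a map $f:M'\to M$ of degree one, equal to the identity on $M\setminus\inte Q^+$, such that $f(P')\subset\overline{P\setminus Q}$ and $\kappa(M')=f^*\kappa(M)$.
\end{lemma}

{\it Proof.} Define $f$ on $R(\sigma)$ by induction on the dimension of the simplex $\sigma$ of $Q^+$, so that $f(R(\sigma))\subset\sigma$ and $f$ is the identity on $\partial Q^+$. Each extension exists because $\sigma$ is an absolute retract. The assertion on $P'$ follows. The map $f$ is a homeomorphism over the non-empty open set $M\setminus Q^+$, so it has degree one.

The PL structures of $Q^+$ and $R(Q^+)$ agree on $\partial Q^+$, and we extend them over an exterior collar as products. They determine lifts of $\kappa(M)$ to $H^4(M,Q^+)$ and of $\kappa(M')$ to $H^4(M',R(Q^+))$. By excision, both lifts are the same element of $H^4(M\setminus\inte Q^+,\partial Q^+)$. Since $f$ is the identity on this pair, $\kappa(M')=f^*\kappa(M)$. $\square\smallskip$

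\begin{prop}\label{p:good}
The submanifold $Y'$ is good.
\end{prop}

{\it Proof.} A component of $Y$ that misses $Q$ is unchanged. We treat the other components of $Y'$ one at a time, and to simplify the notation we assume that $Y'$ is connected. Let $E$ be its universal cover and $\G=\pi_1Y'$. Let $(E_v)_{v\in V}$ be the components of the preimage of $Y$ in $E$, and let $G_v$ be the stabilizer of $E_v$.

Let $X$ be obtained from $E$ by collapsing each $E_v$ to a point $v$, which we call a \emph{cone point}. We collapse connected sets, so $X$ is simply connected. The space $X\setminus V$ covers $\HH(\hat Q)\setminus\{o\}$. Hence $X$ is a piecewise hyperbolic complex with finitely many shapes, which we take to be simplicial. Away from $V$ it is locally finite, locally CAT$(-1)$, and a PL $m$-manifold with boundary.

The link $L_v$ of a cone point $v$ is the preimage of $U$ in $\partial E_v$. It covers a union of components of the link of $o$ in $\HH(\hat Q)$. A cover of a CAT$(1)$ complex is CAT$(1)$, because it has no short closed geodesic. So $X$ satisfies the link condition everywhere, and it is CAT$(-1)$ (\cite{BH}, II.5).

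For each $v$, define $\ell_v:E\to E_v$ as follows. It is the identity on $E_v$. It sends any other point to the direction at $v$ of the geodesic of $X$ leading to the image of that point. This direction lies in $L_v\subset E_v$, and $\ell_v$ is a continuous $G_v$-equivariant retraction.

Since $E$ is simply connected, so is its retract $E_v$. Thus $E_v$ is the universal cover of a component of $Y$, and $G_v$ is the fundamental group of that component. In particular $E_v$ is contractible. The collapse $E\to X$ is therefore a homotopy equivalence, and $Y'$ is aspherical. The group $\G$ is infinite, since it contains some $G_v$ or, if $V=\emptyset$, the fundamental group of a hyperbolized $m$-simplex.

The $1$-skeleton of $X$ is quasi-isometric to $X$, hence hyperbolic. The complex $X$ satisfies a linear isoperimetric inequality, and each of its edges lies in boundedly many triangles, so the $1$-skeleton is fine (see \cite{MP}). The action of $\G$ is cocompact, and free away from $V$. By Theorem \ref{t:fine}, $\G$ is hyperbolic relative to the groups $G_v$. By Theorem \ref{t:refine}, it is hyperbolic relative to the fundamental groups of the components of $\partial M$ contained in $Y'$. $\square\smallskip$

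No assumption was made on the way $U$ sits in $Y$. The same is true of the next statement, which is proved in Section 3.

\begin{prop}\label{p:sphere}
If $Y$ is spherical, so is $Y'$.
\end{prop}

{\it Proof of Theorem \ref{t:hyp}.} Start with a collar $Y$ of $\partial M$. If $M$ is PL with non-empty boundary, a single step with $Q=Q^+=P$ gives $Y'=M'$, and we take $W=M'$.

Assume now that $m\geq6$. Cover $P$ by open subsets $O_1,\dots,O_k$ of $M$ on which $\kappa(M)$ vanishes; at the start we take charts. We show that one step reduces $k$ by one.

The manifold $O_1\cap P$ has $\kappa=0$, so it has a PL structure. The set
$$A=P\setminus(O_2\cup\dots\cup O_k)$$
is a compact subset of it. If $A$ is empty, discard $O_1$. Otherwise choose $Q\subset Q^+\subset O_1\cap P$ as above, with $Q$ a neighbourhood of $A$ in $P$. We have $Q^+\neq M$, either because $Y\neq\emptyset$, or because this is the first step and $O_1$ is a chart.

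By Lemma \ref{l:map}, $f(P')$ misses $A$. So $P'$ is covered by the $k-1$ open sets $f^{-1}(O_2),\dots,f^{-1}(O_k)$, and $\kappa(M')=f^*\kappa(M)$ vanishes on each of them. By Propositions \ref{p:good} and \ref{p:sphere}, $Y'$ is good, and it is spherical if $Y$ is.

After at most $k$ steps, the good submanifold is the whole manifold, which we call $W$. The composition of the maps of Lemma \ref{l:map} is the required map $W\to M$. $\square$

\section{Spheres at infinity, and parabolic groups acting on them}

\subsection{The compactification and its approximations}

We keep the notation of the proof of Proposition \ref{p:good}, and we assume that $Y$ is spherical. Let $\partial_\infty X$ be the Gromov boundary of $X$, and let $\partial X$ be the boundary of the manifold $X\setminus V$. Put $\Lambda_v=\partial G_v$. The hypothesis provides a sphere $S_v\subset\overline E_v=E_v\cup\Lambda_v$, which contains $L_v$ and $\Lambda_v$.

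By Theorems \ref{t:fine} and \ref{t:refine}, $\partial\G$ is the disjoint union of $\partial_\infty X$ and of the sets $\Lambda_v$, and $\overline E_v$ is the closure of $E_v$ in $\overline E$. The space to be identified is therefore
$$\Sigma=S(Y')=\partial_\infty X\ \sqcup\ \partial X\ \sqcup\ \bigsqcup_{v\in V}(S_v\setminus\inte L_v),$$
where $\inte L_v=L_v\setminus\partial L_v$. We extend the collapse $E\to X$ to a map of sets $p\mapsto\bar p$ from $\overline E$ to $X\cup\partial_\infty X$, sending $\overline E_v$ to $v$. We say that $p$ \emph{lies over} $\bar p$.

\begin{lemma}\label{l:conv}
A sequence $p_i$ in $E$ converges to $\xi\in\partial_\infty X$ if and only if $\bar p_i\to\xi$. It converges to $\lambda\in\Lambda_v$ if and only if $\ell_v(p_i)\to\lambda$ in $\overline E_v$.
\end{lemma}

{\it Proof.} The first assertion follows from Theorems \ref{t:fine} and \ref{t:refine}.

For the second, note that a path of length $l$ staying at distance at least $t$ from $v$ in $X$ has an image of length at most $l/\sinh t$ in $L_v$. A geodesic of the $1$-skeleton issuing from $v$ is a uniform quasi-geodesic of $X$. So, after its first edge, its image in $L_v$ has uniformly bounded length. Hence, for a vertex $q\neq v$, the point $\ell_v(q)$ is at bounded distance from the direction of the first edge of any such geodesic to $q$. Moving $p_i$ a bounded distance in $E$, to a vertex of finite valence, moves $\ell_v(p_i)$ a bounded distance in $E_v$. By Theorems \ref{t:fine} and \ref{t:refine}, we conclude that $p_i$ tends to the set $\Lambda_v$ if and only if $\ell_v(p_i)$ leaves every compact subset of $E_v$.

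Suppose that $\ell_v(p_i)\to\lambda$. Choose $g_i\in G_v$ such that $g_i^{-1}\ell_v(p_i)$ stays in a compact subset of $E_v$. Then $g_i\to\lambda$. By the previous paragraph, the points $g_i^{-1}p_i$ stay in a compact subset of $\overline E\setminus\Lambda_v$. All accumulation points of $g_i^{-1}$ are in $\Lambda_v$, so the convergence property gives $p_i\to\lambda$.

Conversely, if $p_i\to\lambda\in\Lambda_v$, then $\ell_v(p_i)$ accumulates only on $\Lambda_v$. By what we have just proved, $\lambda$ is its only accumulation point. $\square\smallskip$

For a closed subset $D\subset X$ whose frontier $\Fr D$ contains no cone point, we put
$$bD=\Fr D\ \cup\ \{p\in\Sigma:\ \bar p\in D\}\ \subset\ \overline E.$$
We write $B(y,\delta)$ for closed balls.

\begin{lemma}\label{l:small}
If $B(y,\delta)$ is a cone on the link of $y$, with no cone point other than possibly $y$, then $bB(y,\delta)$ is an $(m-1)$-sphere.
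\end{lemma}

{\it Proof.} If $y\notin V$, this is the boundary of a PL ball. If $y=v$ is a cone point, it is
$$(S_v\setminus\inte L_v)\ \cup\ (\partial L_v\times[0,\delta])\ \cup\ (L_v\times\{\delta\}).$$
A collar of $\partial U$ in $U$ gives a $G_v$-equivariant homeomorphism from the union of the last two terms onto $L_v$, which is the identity on $\partial L_v\times\{0\}$. It stays at bounded distance from $\ell_v$. By Lemma \ref{l:conv}, it extends by the identity to a homeomorphism onto $S_v$. $\square\smallskip$

Large balls of $X$ may contain infinitely many cone points, so we use other sets to exhaust $X$. Fix a point $x_0$ inside an $m$-simplex. Fix $\epsilon_0>0$ such that the balls of radius $3\epsilon_0$ about the cone points are disjoint and conical. A \emph{domain} is a set
$$D=\{y\in X:\ d(y,C)\leq\epsilon\},$$
where $C$ is a finite union of geodesic segments issuing from $x_0$, and $0<\epsilon<\epsilon_0$. For each $C$ we exclude finitely many values of $\epsilon$, specified in the next proof.

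By convexity of the metric, $d(\cdot,C)$ is strictly increasing along every geodesic from $x_0$, once it is positive. So such a geodesic meets $\Fr D$ at most once, at a point depending continuously on the geodesic. Define $r_D:\overline E\to\overline E$ by $r_D(p)=p$ if $\bar p\in D$, and otherwise let $r_D(p)$ be the point where $[x_0,\bar p]$ meets $\Fr D$.

\begin{lemma}\label{l:domain}
For every domain $D$, the set $bD$ is a closed $(m-1)$-manifold, and $r_D$ is continuous.
\end{lemma}

{\it Proof.} Only finitely many cone points $v$ lie within $\epsilon_0$ of the compact set $C$. We exclude the values $\epsilon=d(v,C)$. For each such $v$, the directions from $v$ to points of $C$ form a compact subset of $L_v$. If the direction of $y$ at $v$ is at distance at least $\pi$ from this subset, then $d(y,C)=d(y,v)+d(v,C)$.

Consequently, if $v\in D$, then outside a compact set of directions at $v$, the set $D$ coincides with the ball $B(v,\epsilon-d(v,C))$. By Lemmas \ref{l:conv} and \ref{l:small}, $bD$ is a manifold near $\Lambda_v$. The rest of $D$ lies in a finite subcomplex of $X$, and it follows that $bD$ is compact.

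On this finite subcomplex, $d(\cdot,C)$ is continuous and subanalytic. Such a function can be triangulated, and subanalytic triangulations are unique up to PL homeomorphism \cite{Shi}. So, except for finitely many values of $\epsilon$, which we exclude, the level set $\Fr D$ is a properly embedded PL hypersurface. Hence $bD$ is a manifold along $\Fr D$. Its remaining points form an open subset of the manifold $\Sigma\cap E$.

Since $E$ is dense in $\overline E$, it suffices to check the continuity of $r_D$ along sequences $p_i$ in $E$. This is clear if the limit is in $E$, and it follows from Lemma \ref{l:conv} if the limit is in $\partial_\infty X$. Suppose that $p_i\to\lambda\in\Lambda_v$. Then $\ell_v(p_i)$ leaves every compact set, so $[x_0,\bar p_i]$ contains $v$ for large $i$. If $v\notin D$, then $r_D(p_i)=r_D(\lambda)$. If $v\in D$, then $\ell_v(r_D(p_i))=\ell_v(p_i)$, so $r_D(p_i)\to\lambda$ by Lemma \ref{l:conv}. $\square\smallskip$

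The last paragraph also proves the continuity of the radial retraction onto a ball as in Lemma \ref{l:small}.

\subsection{Shadows are cell-like}

We will argue by induction on dimension, through links, so we need the same notions in a second and simpler setting. Let $L$ be a locally finite, piecewise spherical CAT$(1)$ complex with finitely many shapes. Assume that it is a PL manifold, possibly disconnected and with boundary, and let $x_0$ be any point of $L$.

A \emph{domain} of $L$ is a closed ball $D$ about $x_0$, of radius less than $\pi$. We put $bD=\Fr D\cup(D\cap\partial L)$, and let $r_D$ be the radial retraction. As in Lemma \ref{l:domain}, we exclude finitely many radii, so that $D$ is a compact manifold with boundary $bD$. For a small ball about any point, $bD$ is a sphere.

The next two lemmas extend those of \cite{DJ}, Section 3b, which concern locally finite manifolds without boundary.

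\begin{lemma}\label{l:A}
In either setting, let $D$ and $D'$ be domains with $D$ contained in the interior of $D'$. Then $r_D:bD'\to bD$ is cell-like.
\end{lemma}

\begin{lemma}\label{l:B}
Let $L$ be as above, of dimension $n$, and embedded in a topological $n$-sphere $S$. Let $u\in L$, and put $O=\{w\in L\setminus\partial L:\ d(u,w)<\pi\}$. Then $S\setminus O$ is cell-like.
\end{lemma}

We prove the two lemmas together. Lemma \ref{l:B} is clear for $n=0$.

\medskip
{\it Proof that Lemma \ref{l:A} in dimension $n$ implies Lemma \ref{l:B} in dimension $n$.} Let $D$ be a domain of $L$ centred at $u$. Then $bD$ has a cell-like map onto the boundary of a small ball, so it is a sphere by Theorem \ref{t:CE}. Push $bD$ slightly into $D$ along a collar. We get a bicollared sphere in $S$, and by the generalized Schoenflies theorem the region outside it is a closed disc. The set $O$ is the increasing union of the manifolds $D\setminus bD$. Hence $S\setminus O$ is a decreasing intersection of closed discs. $\square$

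\medskip
{\it Proof that Lemma \ref{l:B} in dimension $n$ implies Lemma \ref{l:A} in dimension $n+1$.} We use the notation of the first setting; the second is the same without cone points. For $y\in D'\setminus\{x_0\}$, define the \emph{shadow}
$$\Sh(y)=\{p\in bD':\ y\in[x_0,\bar p]\}.$$
It is closed in $bD'$, by Lemma \ref{l:conv}. The fibres of $r_D:bD'\to bD$ are single points and shadows of points of $\Fr D$. So it is enough to prove that all shadows are cell-like. If $y\in\Fr D'$, then $\Sh(y)=\{y\}$. Let $y$ be an interior point of $D'$.

A geodesic splits into maximal intervals, possibly reduced to points, each contained in one open simplex. Their number is bounded in terms of the length, because there are finitely many shapes (\cite{BH}, I.7). Let $c(y)$ be the largest number of such intervals in a geodesic $[y,z]$, where $z\in D'$ and $y\in[x_0,z]$. We use induction on $c(y)$.

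Let $\sigma$ be the open simplex containing $y$. The link $L_y$ of $y$ is the join of the round sphere of directions tangent to $\sigma$ with another complex. A direction tangent to $\sigma$ is thus at distance at least $\pi$ from its antipode, and from no other direction. Let $u\in L_y$ be the direction of $x_0$.

{\it First case: $u$ is tangent to $\sigma$.} The geodesic $[x_0,y]$ extends uniquely until it first reaches a point $y'$ that is in $\Fr D'$ or outside $\sigma$. Either $\Sh(y')$ is a point, or $c(y')<c(y)$; so $\Sh(y')$ is cell-like. If $\sigma\not\subset\partial X$, then $\Sh(y)=\Sh(y')$. If $\sigma\subset\partial X$, then $\Sh(y)$ is $\Sh(y')$ with an arc attached by one end. In both cases $\Sh(y)$ is cell-like.

{\it Second case: $u$ is not tangent to $\sigma$.} This includes the case where $y$ is a vertex or a cone point. Every extension of $[x_0,y]$ leaves $\sigma$ immediately. Choose $\delta$ so small that $B(y,\delta)$ is as in Lemma \ref{l:small} and lies in the interior of $D'$. Put
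$$S=bB(y,\delta),\qquad T=\{p\in S:\ y\in[x_0,\bar p]\}.$$
The radial retraction onto $B(y,\delta)$ gives a continuous map $\Sh(y)\to T$. Each fibre is either a point, or the shadow of a point $y'$ with $d(y,y')=\delta$ and $c(y')<c(y)$. By induction the map is cell-like, so $\Sh(y)$ has the shape of $T$.

The space $S$ is an $n$-sphere, and it contains $\Fr B(y,\delta)$, which we identify with $L_y$. The set $T$ consists of the points of $S$ lying over $y$, and of those whose direction at $y$ is at distance at least $\pi$ from $u$. Let $O\subset L_y$ be as in Lemma \ref{l:B}, so that $S\setminus O$ is cell-like. The set $S\setminus O$ is the union of $T$ and of the radial segments of $\partial X\cap B(y,\delta)$ whose directions are at distance less than $\pi$ from $u$.

Collapse every radial segment of $\partial X\cap B(y,\delta)$ to its initial point, which lies over $y$. The quotient of $S$ is again a sphere: it is $S$ itself, or $L_y/\partial L_y$, or $S_y$, according as $y$ is an interior point, a point of $\partial X$, or a cone point. The sets $T$ and $S\setminus O$ have the same image in this quotient. On each of them, the fibres of the collapse are points, arcs or cones. By Theorem \ref{t:CE}, $T$ has the shape of $S\setminus O$. Hence $\Sh(y)$ is cell-like. $\square$

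\medskip
{\it Proof of Proposition \ref{p:sphere}.} Let $y_1,y_2,\dots$ be a dense sequence in $X$. Put $C_0=\{x_0\}$ and $C_k=\bigcup_{i\leq k}[x_0,y_i]$. Choose domains $D_k$ about $C_k$ with strictly increasing radii, the first one being so small that $bD_0$ is a round sphere. Each $D_k$ lies in the interior of the next, and they cover $X$.

By Lemmas \ref{l:domain} and \ref{l:A}, the spaces $bD_k$ form an inverse sequence of closed $(m-1)$-manifolds and cell-like maps. By Theorem \ref{t:CE}, its limit is homeomorphic to $S^{m-1}$.

The maps $r_{D_k}$ define a continuous map from $\Sigma$ to this limit. Consider a point $(p_k)$ of the limit. If some $p_k$ is not in $\Fr D_k$, then $p_k$ is a point of $\Sigma$ lying over the interior of $D_k$. The sequence is then constant from that index on, and $p_k$ is its only preimage. Otherwise the points $p_k\in\Fr D_k$ lie in order along a geodesic from $x_0$. This geodesic is unbounded, since $X$ is complete and is covered by the interiors of the $D_k$. Its endpoint in $\partial_\infty X$ is then the only preimage of $(p_k)$.

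So the map is a continuous bijection between compact metric spaces, and $\Sigma$ is homeomorphic to $S^{m-1}$. $\square\smallskip$

The proof of Theorem \ref{t:hyp} is now complete.

\subsection{Parabolic groups acting on spheres}

{\it Proof of Theorem \ref{t:parab}.} A maximal parabolic subgroup $H$ acts properly and cocompactly on the complement of a point in $S^n$, that is, on $\R^n$. If $H$ is torsion-free, the action is free, and the quotient is a closed manifold.

Conversely, let $N$ be a closed manifold covered by $\R^n$, and apply Theorem \ref{t:hyp} to $M=N\times[0,1]$. This is possible if $n\geq5$. It is also possible if $N$ is PL, which is always the case for $n\leq3$. The group $\pi_1W$ has boundary $S^n$, and its maximal parabolic subgroups are the conjugates of two copies of $\pi_1N$. $\square\smallskip$

The same argument covers smoothable $4$-manifolds. For PL actions, torsion causes no difficulty.

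\begin{prop}\label{p:torsion}
Let $H$ act properly and cocompactly, by simplicial automorphisms, on a triangulated PL manifold homeomorphic to $\R^n$, with $n\geq1$. Then $H$ is a maximal parabolic subgroup of a relatively hyperbolic group with boundary $S^n$.
\end{prop}

{\it Proof.} Triangulate $\R^n\times[0,1]$ invariantly, and cone off each end to get a complex $K$. Strict hyperbolization is performed simplex by simplex in the barycentric subdivision. So it applies to $K$, and $H$ acts on $\HH(K)$.

Let $X$ be the universal cover of $\HH(K)$, and let $\G$ be the extension of $H$ by $\pi_1\HH(K)$ that acts on it. The complex $X$ is CAT$(-1)$, and the action is cocompact. Each cone point has link $\R^n$ and stabilizer isomorphic to $H$. All other stabilizers are finite.

Replace each cone point $v$ by its link, and attach $E_v=\R^n\times[0,1]$ along it. This gives a manifold $E$ on which $\G$ acts properly and cocompactly, with $S_v=\R^n\cup\{\infty\}$. Neither the proof of relative hyperbolicity in Proposition \ref{p:good} nor the proof of Proposition \ref{p:sphere} needs the action to be free. Hence $\G$ is hyperbolic relative to the stabilizers of the cone points, and its boundary is $S^n$. $\square\smallskip$

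{\it Proof of Corollary \ref{c:bord}.} For the first assertion, apply Theorem \ref{t:hyp} to each component of a null-bordism.

For the second, note that in each step of Section 2, $M'$ is bordant to the disjoint union of $M$ and of the closed PL manifold $R(Q^+)\cup_{\partial Q^+}Q^+$. So $M$ is bordant to the disjoint union of $W$ and of a closed PL manifold. By \cite{CD}, the latter is bordant to a closed locally CAT$(-1)$ manifold. $\square\smallskip$

{\it Proof of Corollary \ref{c:nontri}.} D.~Galewski and R.~Stern \cite{GS} constructed a closed connected $5$-manifold $M_0$ with $Sq^1\kappa(M_0)\neq0$. By their work and Manolescu's theorem \cite{Man}, no closed manifold of dimension at least $5$ with $Sq^1\kappa\neq0$ is triangulable.

Apply Theorem \ref{t:hyp} to $M=M_0\times S^{m-5}$. A map of degree one modulo $2$ is injective on cohomology with coefficients in $\Z/2$. Therefore
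$$Sq^1\kappa(W)=f^*Sq^1\kappa(M)\neq0,$$
and $W$ is not triangulable. The group $\pi_1W$ is torsion-free and hyperbolic, with boundary $S^{m-1}$. By \cite{BL}, every closed aspherical manifold with this fundamental group is homeomorphic to $W$. $\square\smallskip$

These manifolds also give examples for Theorem \ref{t:parab}. The group $\pi_1W$ is simply connected at infinity, since its boundary is a simply connected sphere \cite{BM}. Hence $W$ is covered by $\R^m$, by Stallings' theorem \cite{St}. So, for every $m\geq6$, there is a relatively hyperbolic group with boundary $S^m$ having $\pi_1W$ as a maximal parabolic subgroup. The quotient by this subgroup of the complement of its fixed point is homeomorphic to $W$, and cannot be triangulated.

\end{document}
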